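\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{TheoremNoN}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\ord}{ord}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}

\begin{document}

\title[A lower bound for regularity in every characteristic]{A lower bound for the regularity of polynomial ideals in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13D02, 13P10, 14Q20}
\keywords{Castelnuovo--Mumford regularity, syzygy, Mayr--Meyer ideal}

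\begin{abstract}
Let $\rho_K(n,d)$ be the largest Castelnuovo--Mumford regularity of an ideal generated by forms of degree $\le d$ in $n$ variables over a field $K$. The examples of Mayr and Meyer, as improved by Yap, give a lower bound of about $d^{2^{n/2}}$. We prove that $\rho_K(n,d)\ge c\,d^{\lambda^{n-3}}$ over every field, in particular in characteristic zero, where $\lambda=2^{0.605\ldots}$ is the real root of $\lambda^3=\lambda+2$ and $c>0$ does not depend on $d$. We also determine the order of growth of $\rho_K(n,d)$ for $n\le 6$: in six variables it is exactly $d^5$. The examples come from linear systems in which a high power of a variable is never written down, but is detected as the denominator of a rational function.
\end{abstract}

\maketitle

\section*{Introduction}

The Castelnuovo--Mumford regularity of a homogeneous ideal bounds the degrees of all its syzygies. How large it can be, in terms of the degrees of the generators, is a question that goes back to Hermann \cite{H} and is central to the survey of Bayer and Mumford \cite{BM}. Let $S=K[x_1,\dots,x_n]$ be a polynomial ring over a field $K$, and set
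\[
\rho_K(n,d)=\max\{\reg(I) : 0\ne I\subsetneq S \text{ is generated by forms of degree}\le d\}.
\]
We study the growth of this function in $d$, for each fixed $n$.

Galligo \cite{Ga} and Giusti \cite{Gi} proved that $\rho_K(n,d)\le (2d)^{2^{n-2}}$ in characteristic zero. The bound was extended to all fields by Caviglia and Sbarra \cite{CS} and refined by Chardin, Fall and Nagel \cite{CFN}. For the degrees of syzygies, Lazard \cite{L1,L2} lowered the base of the double exponential from $2$ to $\sqrt3$ by eliminating two variables at a time.

In the other direction, Mayr and Meyer \cite{MM} showed that doubly exponential growth does occur; see also \cite{BS,K}. Their construction repeatedly squares a degree at the cost of some new variables. Yap \cite{Y} reduced the cost of a squaring to two variables, which gives the base $\sqrt2$. To our knowledge this is the best published lower bound. In few variables, Caviglia \cite{Ca} found ideals of regularity $d^2-1$ for $n=4$, and Borna and Mohajer \cite{BoM} found cubic growth for $n=6$; see also \cite{Ch}.

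This leaves two natural problems: whether Yap's rate of growth is the true one, and what the true exponent of $d$ is for a given $n$. We answer the first in the negative over every field, and we solve the second over every field for $n\le 6$. Define
\[
\nu_4=2,\quad \nu_5=3,\quad \nu_6=4,\qquad \nu_{n+3}=\nu_{n+1}+2\nu_n .
\]
By induction $\nu_n\ge\lambda^{n-3}$, where $\lambda=1.5213\ldots$ is the real root of $\lambda^3=\lambda+2$.

\begin{TheoremNoN}
Let $K$ be any field.
\begin{enumerate}[(i)]
\item For every $n\ge4$ there is $c>0$ such that $\rho_K(n,d)\ge c\,d^{\nu_n}$ for all $d\ge1$.
\item There are $c,C>0$ such that $c\,d^5\le\rho_K(6,d)\le C\,d^5$ for all $d\ge 1$. In the same sense, $\rho_K(5,d)$ has order $d^3$ and $\rho_K(4,d)$ has order $d^2$.
\end{enumerate}
\end{TheoremNoN}

The lower bounds are attained by first syzygies. We do not determine the exponent for $n\ge7$. There our results place it between $\nu_n$ and the Fibonacci number $F_{n-1}$.

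In Section \ref{sec:systems} we explain what it means for a linear system to define a polynomial, and we turn a small system defining a high power of a variable into an ideal of high regularity (Theorem \ref{toideal}).

Section \ref{sec:power} contains the new construction. The classical squaring step produces $f^h$ from the $h$-th powers of two auxiliary variables $u,s$. We show that one more variable gives $f^{h^2}$, and two more give $f^{h^3}$, although these further variables occur only in \emph{bounded} degree (Theorem \ref{power}). The reason is that, on a suitable singular variety, the denominators of $(u/s)^h$ vanish to an order proportional to $h$ in the further variables.

In Section \ref{sec:bounds} we iterate this construction (Theorem \ref{lower}). We then prove the upper bound needed to see that the result is optimal for $n\le6$ (Theorem \ref{upper}). Section \ref{sec:examples} illustrates the results in small cases.

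\section{Linear systems, definable polynomials and regularity}\label{sec:systems}

In this section we set up the language in which the examples are built. Its link with regularity is Theorem \ref{toideal}. All rings are commutative, and $K$ is an arbitrary field.

\subsection{Linear systems}

A \emph{system} over a ring $R$ is a finite set of homogeneous linear equations with coefficients in $R$, in finitely many unknowns, two of which are distinguished and called $p$ and $q$. Its \emph{size} is the number of equations plus the number of unknowns.

\begin{definition}
Let $g\in R$ and let $\fa\subseteq R$ be an ideal. A system \emph{defines $g$ modulo $\fa$} if the pairs $(p,q)\in R^2$ that extend to a solution are exactly those with $q-gp\in\fa$.
\end{definition}

This is a special case of definability by positive primitive formulas in the model theory of modules \cite{P}. We need only two formal properties.

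\begin{lemma}\label{formal}
\begin{enumerate}[(i)]
\item If a system defines $g$ modulo $\fa$ over $R$, and $R\to R'$ is flat, then it defines the image of $g$ modulo $\fa R'$ over $R'$.
\item Let $\fa\subseteq\fb$, and let $\Sigma$ be a system over $R/\fa$ that defines the class of $g$ modulo $\fb/\fa$. Suppose that every coefficient of $\Sigma$ has a lift that is defined modulo $\fa$ by a system over $R$. Then $g$ is defined modulo $\fb$ by a system over $R$. Its coefficients are $0$, $\pm1$ and those of the given systems over $R$, and its size is bounded in terms of the sizes of the given systems.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Kernels and images commute with flat base change.

(ii) Replace each product $a\omega$ of a coefficient and an unknown of $\Sigma$ by a new unknown $\omega'$. Adjoin a copy of the system for $a$, with $(\omega,\omega')$ as its distinguished pair. Each equation of $\Sigma$ now says that a sum $\ell$ of unknowns lies in $\fa$. This is expressed by a copy of any one of the given systems over $R$, together with the equations $p=0$ and $q=\ell$ for that copy.
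\end{proof}

\subsection{Definable polynomials}

Fix $n\ge4$ and put $P=K[x_1,\dots,x_{n-1}]$. From now on polynomials and ideals may depend on an integer parameter $t\ge1$. Fix an integer $c\ge1$, independent of $t$, and put
\[
R_t=P/(x_1^{ct},x_2^{ct}).
\]

\begin{definition}
Let $g\in P$ and let $\fa\supseteq(x_1^{ct},x_2^{ct})$ be an ideal of $P$, both depending on $t$. We say that $g$ is \emph{definable modulo $\fa$} if, for every $t$, it is defined modulo $\fa R_t$ by a system over $R_t$ whose coefficients have degree $\le t$ and whose size is bounded independently of $t$.
\end{definition}

\begin{lemma}\label{closure}
Let $k\ge1$ be fixed, and let $g_1,\dots,g_k$ be definable modulo $\fa$. Then:
\begin{enumerate}[(i)]
\item every polynomial of degree $\le t$ is definable modulo $\fa$;
\item $Q(g_1,\dots,g_k)$ is definable modulo $\fa$, for every polynomial $Q$ over $K$ that does not depend on $t$;
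\item $g_1$ is definable modulo $\fa+(g_2,\dots,g_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), express the condition $q-gp\in\fa$ as in the proof of Lemma \ref{formal}. For (ii), apply Lemma \ref{formal}(ii) to the systems $\{\omega=g_1p,\ q=\omega+g_2p\}$ and $\{\omega=g_1p,\ q=g_2\omega\}$, which give sums and products. For (iii), apply it to $q=g_1p+g_2\omega_2+\dots+g_k\omega_k$.
\end{proof}

\subsection{From systems to ideals}

We place the cokernel of a system between two consecutive powers of a complete intersection. A similar device is used by Ullery \cite{U}.

\begin{theorem}\label{toideal}
Let $\nu\ge2$ be an integer. Suppose that $x_{n-1}^{t^\nu}$ is definable modulo an ideal contained in $(x_1,\dots,x_{n-2})$. Then there is $c'>0$ such that $\rho_K(n,d)\ge c'd^\nu$ for all $d\ge1$.
\end{theorem}

\begin{proof}
We may assume that the number $b$ of equations does not depend on $t$. Let $\Phi=(\Phi_{ij})$ be the matrix of the system, with every entry homogenized to degree $t$ by means of $x_n$. Put $X=x_1^{ct}$, $Y=x_2^{ct}$ and
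\[
g_j=\sum_{i=1}^b X^{i-1}Y^{b-i}\Phi_{ij},\qquad I=(g_1,g_2,\dots)+(X,Y)^b\subset S .
\]
The ideal $I$ is generated in degrees $\le bct$.

The module $(X,Y)^{b-1}/(X,Y)^b$ is free over $S/(X,Y)$, with basis the monomials $X^{i-1}Y^{b-i}$. Hence $\sum\omega_jg_j\in(X,Y)^b$ if and only if $\Phi\omega\equiv0$ modulo $(X,Y)$. The module $Z$ of such vectors $\omega$ is therefore a projection of the syzygy module of the listed generators of $I$.

Every solution of the system over $R_t$ can be lifted and homogenized to an element of $Z$. So any homogeneous generators of $Z$ give, for $x_n=1$, generators of the module of solutions. Since there is a solution with $p=1$, one of these generators has $p\notin(x_1,\dots,x_{n-2})$. It satisfies $q\equiv x_{n-1}^{t^\nu}p$ modulo this ideal, so $\deg q\ge t^\nu$.

The syzygy module of the listed generators is the direct sum of the minimal first syzygy module of $I$ and a free module generated in degrees $\le bct$. Thus, once $t^\nu>bct$, the ideal $I$ has a minimal first syzygy of degree $\ge t^\nu$, and $\reg(I)\ge t^\nu-1$. For large $d$ take $t=\lfloor d/(bc)\rfloor$, and decrease $c'$ to cover the remaining values of $d$.
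\end{proof}

\section{The power systems}\label{sec:power}

This section is devoted to the following result. Its essential feature is that $f$ and the $z_i$ occur in the systems with degrees that do not depend on $h$.

\begin{theorem}\label{power}
Let $r\in\{0,1,2\}$ and $\Lambda=K[f,u,s,z_1,\dots,z_r]$. There is a system with coefficients in $\Lambda[U,V]$ such that, for every $h\ge1$, its specialization at $U=u^h$, $V=s^h$ defines
\[
f^{h^{r+1}}\quad\text{modulo}\quad(u,s,z_1,\dots,z_r)
\]
over the ring $\overline\Lambda=\Lambda/(u^{50h},s^{50h})$.
\end{theorem}

For $p\in\overline\Lambda$, let $p_0\in K[f]$ be its class modulo $(u,s,z_1,\dots,z_r)$. It is enough to find a system with the following two properties:
\begin{itemize}
\item[(E)] there is a solution with $p=1$ and $q=f^{h^{r+1}}$;
\item[(U)] every solution satisfies $q_0=f^{h^{r+1}}p_0$.
\end{itemize}
Indeed, we may then replace $q$ in the equations by $q+u\tau+s\tau'+\sum z_i\tau_i$, with new unknowns $\tau,\tau',\tau_i$.

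The case $r=0$ is the squaring step that underlies \cite{MM,Y,Ca}. It is given by the single equation
\begin{equation}\label{classical}
u^hp-s^hq=(u-fs)\,\omega .
\end{equation}
Property (E) is clear. For (U), take the part of degree $h$ in $u,s$ and substitute $u=fs$. We now assume that $r\in\{1,2\}$.

\subsection{An auxiliary ring}

Let $B=K[f,\varepsilon,y,z]$, and let $A\subset B$ be the $K[f]$-span of the monomials
\[
z^iy^j\varepsilon^k\qquad\text{with }k\le i+2j .
\]
Thus $A$ is the $K[f]$-algebra generated by $z,\varepsilon z,y,\varepsilon y,\varepsilon^2y$. Put $\theta=f+\varepsilon$, and make $A$ a $\Lambda$-algebra by
\[
s\mapsto\varepsilon y,\qquad u\mapsto\theta\varepsilon y,\qquad z_1\mapsto y+\varepsilon z,\qquad z_2\mapsto z .
\]
When $r=1$ we set $z=0$ and omit $z_2$ throughout. We use the same letters for elements of $\Lambda$ and for their images. We have
\[
v:=u-fs=\varepsilon s=\varepsilon^2y,\qquad \varepsilon z=z_1-y,\qquad y^2=z_1y-z_2s .
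\]
Hence $A=\Lambda+\Lambda y$. Let $\overline A=A/(u^{50h},s^{50h})A$.

We will write linear equations in $\overline A$, with unknowns $p,q$ in $\overline\Lambda$ and further unknowns in $\overline A$. Their coefficients will be fixed polynomials in $y$, $u^h$, $s^h$ and the variables of $\Lambda$. Such equations amount to a system of the kind required in Theorem \ref{power}. To see this, write each unknown in $\overline A$ as $\omega'+\omega''y$ with $\omega',\omega''\in\overline\Lambda$, and reduce the powers of $y$. An equation $\ell'+\ell''y=0$ in $\overline A$ then says that $(\ell',\ell'')$ is a $\overline\Lambda$-combination of a fixed finite set of generators of $\ker(\Lambda^2\to A)$. This set does not depend on $h$.

We grade $B$ by giving $f,z,y,\varepsilon$ the \emph{weights} $0,1,2,2$. For $\xi\in B$, let $[\xi]_w$ be its component of weight $w$, and let $\ord\xi$ be the least $w$ with $[\xi]_w\ne0$. Note that $\ord u=\ord s=4$, and that $[p]_0=p_0$ for $p\in\Lambda$. Solutions in $\overline A$ will always be represented by arbitrary lifts to $A$.

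\subsection{Orders and divisibility}

The first condition says that $\omega$ is a denominator for $(u/s)^w$. For $w\in\{16h,\,20h,\,20h+1\}$ let
\[
O_w(\omega):\qquad u^w\omega=s^w\omega'\ \text{ in $\overline A$, for some }\omega' .
\]

\begin{lemma}\label{order}
Let $A_{(w)}$ be the $K[f]$-span of the monomials $z^iy^j\varepsilon^k$ with $k\le i+2j-w$.
\begin{enumerate}[(i)]
\item Every $\omega\in A_{(w)}$ satisfies $O_w(\omega)$.
\item If $\omega\in A$ satisfies $O_w(\omega)$, then $\ord\omega\ge w$ and $[\omega]_w\in K[f,y,z]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $\theta^w$ is monic of degree $w$ in $\varepsilon$. Looking at the coefficient of each $z^iy^j$, we see that $\theta^w\omega\in A$ if and only if $\omega\in A_{(w)}$. Since $u=\theta s$, this proves (i).

For (ii), grade $A$ by the total degree in $y$ and $z$. Then $u$ and $s$ are homogeneous of degree $1$. So the components of $\omega$ of degree $<50h-w$ satisfy the equation in $A$ itself, and they lie in $A_{(w)}$. The other components have order $\ge50h-w>w$. Finally, a monomial of $A_{(w)}$ has weight $i+2j+2k\ge w+3k$.
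\end{proof}

The second condition expresses divisibility by one of the polynomials
\[
G_0=\varepsilon-y,\qquad G_1=\varepsilon-\theta^hy,\qquad G_2=\varepsilon^4-z^2y^3 ,
\]
the last of which is used only for $r=2$. Their components of lowest weight are
\[
G_0^*=G_0,\qquad G_1^*=\varepsilon-f^hy,\qquad G_2^*=G_2 .
\]
Each $G_i^*$ is monic of positive degree in $\varepsilon$, so it divides no non-zero element of $K[f,y,z]$. The following elements of $A$ are allowed as coefficients:
\begin{align*}
s^{h+4}G_0&=s^{h+3}v-s^{h+4}y,\\
s^{h+4}G_1&=s^{h+3}v-s^4u^hy,\\
s^{h+4}G_2&=s^hv^4-s^{h+4}z^2y^3 .
\end{align*}
Let
\[
D_i(\xi):\qquad s^{7h+4}\,\xi=(s^{h+4}G_i)\,\eta\ \text{ in $\overline A$, for some }\eta .
\]

\begin{lemma}\label{divide}
Let $\xi\in A$.
\begin{enumerate}[(i)]
\item If $\xi=G_i\gamma$ with $\gamma\in B$ and $\deg_\varepsilon\gamma\le6h$, then $D_i(\xi)$ holds.
\item If $D_i(\xi)$ holds and $\ord\xi\ge w$, where $w\le20h$, then $G_i^*$ divides $[\xi]_w$ in $B$.
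\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $\eta=s^{6h}\gamma$, which lies in $A$.

For (ii), assume $[\xi]_w\ne0$. In $A$, the two sides of the equation differ by an element of order at least $200h>4(7h+4)+w$. So their components of lowest weight agree, and $G_i^*$ divides $s^{7h+4}[\xi]_w$. It remains to note that $G_i^*$ is prime to $s=\varepsilon y$.
\end{proof}

For $\alpha$ satisfying $O_{16h}(\alpha)$ we write $\alpha^\circ=[\alpha]_{16h}\in K[f,y,z]$. The next lemma lets us pass between these forms and the unknowns $p,q$.

\begin{lemma}\label{anchor}
Put $m_0=y^{8h}$ and $m_2=z^{2h}y^{7h}$. For $i\in\{0,2\}$, let $N_i(p,\alpha)$ be the conjunction of $O_{16h}(\alpha)$ and $D_i(\alpha-s^{4h}p)$.
\begin{enumerate}[(i)]
\item $N_i(p,p\,m_i)$ holds for every $p\in K[f]$.
\item $N_i(p,\alpha)$ implies $\alpha^\circ=p_0\,m_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $s^{4h}-m_i=G_i\gamma$ with $\deg_\varepsilon\gamma<4h$, and $m_i\in A_{(16h)}$. This gives (i). In (ii), Lemma \ref{divide} shows that $G_i$ divides $\alpha^\circ-p_0s^{4h}$. Hence it divides $\alpha^\circ-p_0m_i$, which lies in $K[f,y,z]$.
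\end{proof}

\subsection{Multiplication of leading forms}

We now restrict one element $\omega$ to both hypersurfaces $G_1=0$ and $G_0=0$. If its leading form does not involve $\varepsilon$, the two restrictions have the same leading form. On the other hand, the leading forms of the two restrictions of $s^h$ differ by the factor
\[
g:=f^{h^2}.
\]
Let $M(\alpha,\beta)$ be the condition that there exist $\omega,\pi,\sigma$ satisfying
\begin{gather*}
O_{16h}(\alpha),\qquad O_{16h}(\beta),\qquad O_{20h}(\omega),\qquad O_{20h+1}(\pi),\\
D_1(s^h\alpha-\omega-\pi-s^{6h}\sigma),\qquad D_0(s^h\beta-\omega).
\end{gather*}

\begin{lemma}\label{mult}
\begin{enumerate}[(i)]
\item $M(\alpha,g\alpha)$ holds for every $K[f]$-combination $\alpha$ of the monomials $z^iy^j$ with $i+2j=16h$ and $j\ge6h$.
\item $M(\alpha,\beta)$ implies $\beta^\circ=g\,\alpha^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
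(i) By linearity we may take $\alpha=z^iy^j$. Put $\omega=gy^{2h}\alpha$. Then $\alpha$ and $g\alpha$ lie in $A_{(16h)}$, and $\omega$ lies in $A_{(20h)}$. Moreover
\[
s^hg\alpha-\omega=gy^h\alpha\,(\varepsilon^h-y^h),
\]
so the condition $D_0$ holds by Lemma \ref{divide}(i).

Since $G_1\equiv\varepsilon$ modulo $y$, we have $K[f][[\varepsilon,y]]/(G_1)=K[f][[y]]$. In this ring $\varepsilon\equiv f^hy$ modulo $y^2$. Hence
\[
\varepsilon^h=gy^h+y^{h+1}\delta+G_1\gamma
\]
for some $\delta\in K[f][[y]]$ and $\gamma\in K[f][[\varepsilon,y]]$. Truncate $\delta$ and $\gamma$ modulo $(\varepsilon^{6h},y^{5h})$. The error is then a polynomial in this ideal, of degree $<7h$ in $\varepsilon$. We obtain an identity of polynomials
\begin{equation}\label{trunc}
\varepsilon^h=gy^h+y^{h+1}\delta+G_1\gamma+\varepsilon^{6h}\gamma'+y^{5h}\gamma'',
\end{equation}
where $\delta\in K[f,y]$, and where $\gamma,\gamma',\gamma''$ have degrees in $\varepsilon$ less than $6h,h,6h$ respectively. Set
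\[
\pi=(y^{2h+1}\delta+y^{6h}\gamma'')\,\alpha,\qquad \sigma=\gamma'z^iy^{j-5h}.
\]
Then $\sigma\in A$, because $j-5h\ge h$. Also $\pi\in A_{(20h+1)}$. Indeed, its first summand does not involve $\varepsilon$ and has order $\ge20h+2$, and for the second we have $6h\le28h-(20h+1)$. Multiplying \eqref{trunc} by $y^h\alpha$ gives
\[
s^h\alpha-\omega-\pi-s^{6h}\sigma=G_1\cdot\gamma y^h\alpha ,
\]
so the condition $D_1$ holds as well.

(ii) By Lemma \ref{order}, the arguments of $D_1$ and $D_0$ have order $\ge20h$, and the terms $\pi$ and $s^{6h}\sigma$ have order $>20h$. By Lemma \ref{divide},
\[
\varepsilon-f^hy\ \text{ divides }\ \varepsilon^hy^h\alpha^\circ-[\omega]_{20h},\qquad
\varepsilon-y\ \text{ divides }\ \varepsilon^hy^h\beta^\circ-[\omega]_{20h}.
\]
None of $\alpha^\circ,\beta^\circ,[\omega]_{20h}$ involves $\varepsilon$. Substituting for $\varepsilon$, we find
\[
gy^{2h}\alpha^\circ=[\omega]_{20h}=y^{2h}\beta^\circ .\qedhere
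\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{power}]
For $r=1$ we take the conditions
\[
N_0(p,\alpha),\qquad N_0(q,\beta),\qquad M(\alpha,\beta).
\]
By Lemmas \ref{anchor} and \ref{mult}, they are satisfied by $p=1$, $q=g$, $\alpha=y^{8h}$, $\beta=gy^{8h}$. By the same lemmas, every solution has $q_0y^{8h}=gp_0y^{8h}$. This proves (E) and (U).

For $r=2$ we take the conditions
\[
N_2(p,\alpha),\qquad N_0(q,\beta),\qquad M(\xi,\xi'),\qquad y(\alpha-\beta)=z^2\xi-y\xi' .
\]
They are satisfied by $p=1$, $q=g^h$, $\alpha=m_2$, $\beta=g^hm_0$ and
\[
\xi=\sum_{i=0}^{h-1}g^{h-1-i}z^{2i}y^{8h-i},\qquad \xi'=g\xi .
\]
For an arbitrary solution, the component of weight $16h+2$ of the last equation is
\[
y^{7h+1}(p_0z^{2h}-q_0y^h)=(z^2-gy)\,\xi^\circ .
\]
Hence $z^2-gy$ divides $(p_0g^h-q_0)y^{8h+1}$, which does not involve $z$. It follows that $q_0=g^hp_0=f^{h^3}p_0$.
\end{proof}

We will use the theorem in the following form.

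\begin{corollary}\label{use}
Let $\fp=(x_1,\dots,x_l)\subset P$, where $l\ge0$, and let $r\le 2$. Let $f,u,s,z_1,\dots,z_r$ be positive powers of distinct variables outside $\fp$, and let $h\ge1$. The exponents and $h$ may depend on $t$. If $f,u,s,z_1,\dots,z_r,u^h,s^h$ are definable modulo $\fp+(u^{50h},s^{50h})$, then $f^{h^{r+1}}$ is definable modulo $\fp+(u,s,z_1,\dots,z_r)$.
\end{corollary}

\begin{proof}
The ring $P/\fp$ is free over $\Lambda$, so $P/(\fp+(u^{50h},s^{50h}))$ is free over $\overline\Lambda$. By Lemma \ref{formal}(i), the system of Theorem \ref{power} defines $f^{h^{r+1}}$ over this ring. Its coefficients are definable by Lemma \ref{closure}(ii), and Lemma \ref{formal}(ii) applies.
\end{proof}

\section{Bounds for the regularity}\label{sec:bounds}

We now prove the theorem stated in the Introduction, beginning with the lower bounds.

\subsection{Lower bounds}

Define triples of integers, for $m\ge2$, by
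\begin{equation}\label{triples}
(a_2,b_2,e_2)=(1,1,1),\qquad (a_{m+1},b_{m+1},e_{m+1})=(b_m-a_m,\ e_m,\ e_m+2a_m).
\end{equation}
By induction $0\le a_m\le b_m\le e_m$. For an integer $C\ge1$ put
\[
\fa_{m,C}=\bigl(x_1,\dots,x_{m-2},\ x_{m-1}^{Ct^{a_m}},\ x_m^{Ct^{b_m}}\bigr).
\]

\begin{lemma}\label{iterate}
Let $2\le m\le n-2$ and $C\ge1$. For a suitable value of the constant $c$ of Section \ref{sec:systems}, the following monomials are definable modulo $\fa_{m,C}$:
\[
x_{m-1}^{t^i}\ \ (0\le i\le a_m),\qquad x_m^{t^i}\ \ (0\le i\le b_m),\qquad x_j^{t^i}\ \ (j>m,\ 0\le i\le e_m).
\]
\end{lemma}

\begin{proof}
For $m=2$ take $c=C$. Each listed monomial $g$ has degree $\le t$ and is defined by the equation $q=gp$.

To pass from $m$ to $m+1$, write $(a,b,e)$ for $(a_m,b_m,e_m)$, and use the statement for $m$ with $50C$ in place of $C$. Put
\[
\fp=(x_1,\dots,x_{m-2}),\quad h=t^a,\quad u=x_{m-1},\quad s=x_m^{Ct^{b-a}},\quad z_1=x_{m+1}^{Ct^e}.
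\]
Then $u^h=x_{m-1}^{t^a}$ and $s^h=x_m^{Ct^b}$, and
\[
\fa_{m,50C}\ \subseteq\ \fp+(u^{50h},s^{50h})\ \subseteq\ \fp+(u,s)\ \subseteq\ \fp+(u,s,z_1)=\fa_{m+1,C}.
\]
By Lemma \ref{closure}(ii), the monomials $u,s,z_1,u^h,s^h,u^{50h},s^{50h}$ are definable modulo the first ideal of this chain. By Lemma \ref{closure}(iii), whatever is definable modulo one of the four ideals is then definable modulo the later ones. This gives the required powers of $x_m$ and $x_{m+1}$, as well as $x_j^{t^i}$ for $j>m+1$ and $0\le i\le e$.

Now apply Corollary \ref{use} to each $f=x_j^{t^i}$ with $j>m+1$ and $0\le i\le e$, once with $r=0$ and once with $r=1$. It shows that $x_j^{t^{i+a}}$ and $x_j^{t^{i+2a}}$ are definable modulo $\fa_{m+1,C}$. Since $a\le e$, we have obtained all the exponents $t^0,t^1,\dots,t^{e+2a}$.
\end{proof}

\begin{theorem}\label{lower}
Let $K$ be any field. For every $n\ge4$ there is $c'>0$ such that $\rho_K(n,d)\ge c'd^{\nu_n}$ for all $d\geq 1$. For $n=6$ the same holds with the exponent $5$.
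\end{theorem}

\begin{proof}
Use Lemma \ref{iterate} with $m=n-2$ and $C=50$. Then use Corollary \ref{use} with $r=0$, $\fp=(x_1,\dots,x_{m-2})$ and
\[
h=t^{a_m},\qquad u=x_{m-1},\qquad s=x_m^{t^{b_m-a_m}},\qquad f=x_{n-1}^{t^{e_m}}.
\]
We find that $x_{n-1}^{t^{a_m+e_m}}$ is definable modulo an ideal contained in $(x_1,\dots,x_{n-2})$.

The linear map in \eqref{triples} has characteristic polynomial $X^3-X-2$, and $a_m+e_m$ equals $2,3,4$ for $m=2,3,4$. Hence $a_m+e_m=\nu_{m+2}$ for all $m\geq 2$, and the first statement follows from Theorem \ref{toideal}.

Let $n=6$ and $c=50$. Apply Corollary \ref{use} with $r=2$, $\fp=0$ and
\[
h=t,\quad u=x_1,\quad s=x_2,\quad z_1=x_3^{50t},\quad z_2=x_4^{50t},\quad f=x_5^t .
\]
It shows that $x_5^{t^4}$ is definable modulo $(x_1,x_2,x_3^{50t},x_4^{50t})$. So are $x_3,x_4,x_3^t,x_4^t$, by Lemma \ref{closure}(i). Apply the corollary again, with $r=0$, $\fp=(x_1,x_2)$ and
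\[
h=t,\quad u=x_3,\quad s=x_4,\quad f=x_5^{t^4}.
\]
Then $x_5^{t^5}$ is definable modulo $(x_1,\dots,x_4)$, and we conclude by Theorem \ref{toideal}.
\end{proof}

\subsection{Optimality in at most six variables}

The upper bound refines Lazard's idea \cite{L1,L2} that the minors of one matrix control the elimination of two variables. We let consecutive pairs of variables overlap. The argument does not depend on $n$, so we give it in general. Throughout, $F_1=F_2=1,\ F_3=2,\dots$ are the Fibonacci numbers, and the constants implied by $O(\cdot)$ depend only on $n$.

\begin{lemma}\label{minors}
Let $T$ be a polynomial ring over $K$, and let $M$ be the cokernel of a matrix $\Phi\colon T^a\to T^b$ of rank $r$. Let $\Delta$ be the greatest common divisor of its $r\times r$ minors $\delta$, and let $\fg$ be the ideal generated by the quotients $\delta/\Delta$ (with $\fg=T$ if $r=0$). Then $\fg$ lies in no prime of height one, and it annihilates:
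\begin{enumerate}[(i)]
\item every element of $M$ supported in codimension $\ge2$;
\item the cokernel of $M\to M^{**}$, where $*$ denotes the dual over $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is clear. Fix a minor $\delta\ne0$, taken from the columns $\Phi_1,\dots,\Phi_r$ and a set $J$ of rows.

(i) Let $w\in T^b$ represent such an element. Cramer's rule gives $\delta w=\sum\delta_i\Phi_i$, where $\delta_i$ is obtained from $\delta$ by replacing $\Phi_i$ with $w$. At each prime of height one, $w$ is a combination of the columns of $\Phi$. Hence $\Delta$ divides every $\delta_i$, and $(\delta/\Delta)w$ lies in the image of $\Phi$.

(ii) Over the field of fractions, let $\varpi$ be the projection along the column space of $\Phi$ onto the span of the basis vectors outside $J$. Its non-zero entries have the form $\pm\delta'/\delta$, with $\delta'$ an $r\times r$ minor. So $(\delta/\Delta)\varpi$ is defined over $T$. This shows that multiplication by $\delta/\Delta$ on $M/(\text{torsion})$ factors through $T^b$. Taking double duals proves (ii).
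\end{proof}

Fix a homogeneous ideal $0\ne I\subsetneq S$ generated in degrees $\le d$. Given forms $g_1,g_2,\dots$, put $M_k=S/(I+(g_1,\dots,g_k))$. Let $\Gamma_k$ be the largest submodule of $M_k$ of dimension $<n-k$.

\begin{definition}
A regular sequence of forms $g_1,\dots,g_k$ is \emph{good} if $g_j\Gamma_{j-1}=0$ for all $j$. It is \emph{normalized} if
\[
g_j\equiv x_j^{m_j}\pmod{(x_{j+1},\dots,x_n)}
\]
for all $j$, where $m_j=\deg g_j$ and $d\le m_1\le\dots\le m_k$.
\end{definition}

A normalized sequence is a Gr\"obner basis for the reverse lexicographic order, since its leading terms $x_j^{m_j}$ are pairwise coprime. Hence $S/(g_1,\dots,g_k)$ is free over $T_k=K[x_{k+1},\dots,x_n]$, with basis
\[
\mathcal B_k=\{x_1^{i_1}\cdots x_k^{i_k} : i_j<m_j\text{ for all }j\}.
\]

\begin{lemma}\label{size}
If $g_1,\dots,g_k$ is normalized, then $M_k$ has a graded presentation over $T_k$ all of whose minors have degree $O(d\,m_1\cdots m_k)$.
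\end{lemma}

\begin{proof}
Let $\mathcal B_k^+$ be the set of monomials $x_1^{i_1}\cdots x_k^{i_k}$ with $i_j<m_j+d$ for all $j$. For $\mu\in\mathcal B_k^+$, let $\ell_k(\mu)$ be the largest degree of a coefficient of its normal form, written in the basis $\mathcal B_k$ (or $0$ if the normal form vanishes). Put $E_k=\sum_\mu\ell_k(\mu)$, so that $E_0=0$.

Write $\mu=\mu'x_k^i$ with $\mu'\in\mathcal B_{k-1}^+$. If $i+\ell_{k-1}(\mu')<m_k$, then $x_k^i$ times the normal form of $\mu'$ modulo $g_1,\dots,g_{k-1}$ is already in normal form. In this case $\ell_k(\mu)\le\ell_{k-1}(\mu')$. There are at most $d+\ell_{k-1}(\mu')$ other values of $i$, and for them $\ell_k(\mu)\le\deg\mu=O(m_k)$. Therefore
\[
E_k=O\bigl(m_k(E_{k-1}+d\,|\mathcal B_{k-1}^+|)\bigr),
\]
and by induction $E_k=O(d\,m_1\cdots m_k)$.

Present $M_k$ with the generators $\mathcal B_k^+$ and relations of two kinds. Those of the first kind identify each $\mu\in\mathcal B_k^+\setminus\mathcal B_k$ with its normal form. Those of the second kind are the products of the generators of $I$ with the elements of $\mathcal B_k$; their entries have degree $\le d$. Every minor thus has degree at most $E_k+d\,|\mathcal B_k^+|$.
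\end{proof}

\begin{lemma}\label{step}
Let $g_1,\dots,g_{k+1}$ be good and normalized. Then $\Gamma_k$ injects into $M_{k+1}$. Moreover $w^2\Gamma_{k+1}=0$ for every $w\in\fg$, where $\fg\subseteq T_k$ is the ideal attached by Lemma \ref{minors} to a presentation of $M_k$.
\end{lemma}

\begin{proof}
Write $g=g_{k+1}$. Over $T_k$, the module $\Gamma_k$ is the torsion of $M_k$. The associated primes of the $S$-module $N=M_k/\Gamma_k$ are minimal over $(g_1,\dots,g_k)$, so $g$ is a non-zero divisor on $N$. Since $g\Gamma_k=0$, we get an exact sequence
\[
0\longrightarrow\Gamma_k\longrightarrow M_{k+1}\longrightarrow N/gN\longrightarrow0 .
\]

The form $g$ induces an injective endomorphism of the reflexive $T_k$-module $N^{**}$. So $N^{**}/gN^{**}$ has no associated prime of height $\ge2$ in $T_k$. But $\Gamma_{k+1}$ is supported in codimension $\ge2$. Its image in $N/gN$ therefore lies in the kernel of $N/gN\to N^{**}/gN^{**}$. By the snake lemma this kernel embeds in $N^{**}/N$, which is annihilated by $w$. Thus $w\Gamma_{k+1}$ is a submodule of $\Gamma_k\subseteq M_k$ supported in codimension $\ge2$, and it is annihilated by $w$ in turn.
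\end{proof}

\begin{theorem}\label{upper}
For every field $K$ and every $n\ge2$ we have $\rho_K(n,d)=O(d^{F_{n-1}})$.
\end{theorem}

\begin{proof}
We may assume that $K$ is infinite. We will construct, in suitable coordinates, a good normalized sequence $g_1,\dots,g_{n-1}$ with $m_j=O(d^{F_j})$. Suppose that we have $g_1,\dots,g_k$, together with a form $\varphi$ of degree $O(d^{F_{k+1}})$ such that $g_1,\dots,g_k,\varphi$ is good. For $k=0$ we take for $\varphi$ a non-zero generator of $I$.

After a general linear change of $x_{k+1},\dots,x_n$, the ideal
\[
(g_1,\dots,g_k,\varphi,x_{k+2},\dots,x_n)
\]
is an Artinian complete intersection. It contains $x_{k+1}^{m_{k+1}}$ for $m_{k+1}=m_1+\dots+m_k+\deg\varphi+d$. So there is a form $g_{k+1}\in(g_1,\dots,g_k,\varphi)$ congruent to $x_{k+1}^{m_{k+1}}$ modulo $(x_{k+2},\dots,x_n)$. The sequence $g_1,\dots,g_{k+1}$ is good and normalized.

If $k+1<n-1$, we need the next form $\varphi$. Let $\fg$ be attached to the presentation of $M_k$ in Lemma \ref{size}. The minimal primes of $(g_1,\dots,g_{k+1})$ contract to primes of height one in $T_k$. These contain neither $\fg$ nor all the linear forms of $T_k$. Hence some form $w\in\fg$ of positive degree $O(d\,m_1\cdots m_k)$ avoids them all. By Lemma \ref{step}, the sequence $g_1,\dots,g_{k+1},w^2$ is good. The degree of $w^2$ is $O(d^{F_{k+2}})$, because $1+F_1+\dots+F_k=F_{k+2}$. This completes the construction.

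Let $\fm=(x_1,\dots,x_n)$. By Lemma \ref{step}, $H^0_\fm(S/I)$ injects into the torsion of the $K[x_n]$-module $M_{n-1}$. This module has generators and relations in degrees $O(m_{n-1})$. So $H^0_\fm(S/I)$ lives in degrees $O(d^{F_{n-1}})$.

For a general linear form $\ell$, the module $(I:\ell)/I$ is contained in $H^0_\fm(S/I)$, and
\[
\reg(S/I)\le\max\{\reg((I:\ell)/I),\ \reg(S/(I,\ell))\}
\]
by \cite[Proposition 20.20]{E}. The theorem follows by induction on $n$, starting from $\rho_K(1,d)=d$.
\end{proof}

Since $F_3=2$, $F_4=3$ and $F_5=5$, Theorems \ref{lower} and \ref{upper} give the remaining part of the theorem of the Introduction.

\begin{corollary}
Over every field, $\rho_K(n,d)$ has order $d^2$, $d^3$, $d^5$ for $n=4,5,6$ respectively.
\end{corollary}

\section{Examples}\label{sec:examples}

We end by following the construction in a small case and by comparing the exponents.

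\begin{example}
Let $n=7$. The triples \eqref{triples} for $m=2,3,4,5$ are
\[
(1,1,1),\qquad(0,1,3),\qquad(1,3,3),\qquad(2,3,5).
\]
The second triple says that $x_4^{t^3},x_5^{t^3},x_6^{t^3}$ are definable modulo $(x_1,x_2^C,x_3^{Ct})$. Equation \eqref{classical}, applied to $x_1$ and $x_2$, gives only the exponent $t^2$. The additional factor $t$ comes from $z_1=x_3^{Ct}$, and it leaves all the lower powers of $x_3$ available for later steps. The last triple says that $x_6^{t^5}$ is definable modulo $(x_1,x_2,x_3,x_4^{Ct^2},x_5^{Ct^3})$. One use of \eqref{classical} with $h=t^2$ then gives ideals generated in degrees $O(t)$ with a minimal first syzygy of degree at least $t^7$.
\end{example}

\begin{example}
The table lists exponents of $d$. The first row is obtained by squaring with two new variables at a time, which is the rate of \cite{Y}.
\[
\begin{array}{l|ccccccccc}
n&4&5&6&7&8&9&10&11&12\\\hline
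\text{repeated squaring}&2&2&4&4&8&8&16&16&32\\
\text{Theorem \ref{lower}}&2&3&5&7&10&15&24&35&54\\
\text{Theorem \ref{upper}}&2&3&5&8&13&21&34&55&89
\end{array}
\]
The first case that our results do not decide is $n=7$, where $\rho_K(7,d)$ lies between constant multiples of $d^7$ and $d^8$.
\end{example}

\end{document}
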